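# The Ericksen–Leslie system as a global limit of the Doi–Onsager equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Ericksen–Leslie system from the Doi–Onsager kinetic equation for all time and all data of finite energy. As the Deborah number tends to zero, weak solutions of the kinetic system converge along a subsequence to a weak solution of the Ericksen–Leslie system. The limit has the full Leslie stress, carries the elastic force in Leslie's form, and satisfies the energy inequality. The elastic energy may concentrate on curves, and the main point is that this produces no force in the limit. The proof combines a monotonicity formula for the nonlocal energy with divergence-free test functions built from Stokeslets.

## 1. Introduction

Nematic liquid crystals have a continuum description and a molecular one. The continuum theory of Ericksen [10] and Leslie [18] couples the velocity $v$ to a unit director $n$. With one elastic constant $k_F$, it reads

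$$
\begin{cases}
\partial_tv+v\cdot\nabla v=-\nabla p+\nu\Delta v+\nabla\cdot(\sigma^L+\sigma^E),\qquad \nabla\cdot v=0,\\
n\times(k_F\Delta n-\gamma_1N-\gamma_2Dn)=0.
\end{cases}\tag{1.1}
$$

Here $\nu>0$, $\kappa=(\nabla v)^T$, $D=\frac12(\kappa^T+\kappa)$, $\Omega=\frac12(\kappa^T-\kappa)$ and $N=\partial_tn+v\cdot\nabla n+\Omega n$. Juxtaposed vectors denote tensor products, and $(\nabla\cdot\sigma)_j=\partial_i\sigma_{ij}$. The stresses are $\sigma^E=-k_F\nabla n\odot\nabla n$ and

$$
\sigma^L=\alpha_1(nn:D)nn+\alpha_2nN+\alpha_3Nn+\alpha_4D+\alpha_5n(Dn)+\alpha_6(Dn)n .
$$

For smooth solutions, $\nabla\cdot\sigma^E$ differs by a gradient from the force

$$
F_i=-\partial_in\cdot(\gamma_1N+\gamma_2Dn).\tag{1.2}
$$

This form of the momentum equation is due to Leslie [19].

The molecular theory [7, 9] uses a probability density $f(t,x,\cdot)$ of orientations $m\in\mathbb S^2$. We take $x\in\mathbb T^3=\mathbb R^3/\mathbb Z^3$. With the normalization of [27], the Doi–Onsager system is

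$$
\begin{cases}
\partial_tf+v\cdot\nabla f=\frac1\varepsilon\operatorname{div}_m(f\nabla_m\mu)-\operatorname{div}_m\big(f(I-mm)\kappa m\big),\\
\partial_tv+v\cdot\nabla v=-\nabla p+\nu\Delta v+\frac12\nabla\cdot(D:\langle mmmm\rangle_f)+\frac1\varepsilon(\nabla\cdot\tau^e+F^e),\quad\nabla\cdot v=0 .
\end{cases}\tag{1.3}
$$

Here $\varepsilon$ is the Deborah number and $\langle\cdot\rangle_f=\int_{\mathbb S^2}(\cdot)f\,dm$. We write $\delta=\sqrt\varepsilon$, $g_\varepsilon=\delta^{-3}g(\cdot/\delta)$ and

$$
Q=Q[f]=\langle mm-\tfrac13I\rangle_f,\qquad P=g_\varepsilon*Q .
$$

For the Maier–Saupe interaction $\alpha|m\times m'|^2g_\varepsilon(x-x')$, the chemical potential is $\mu=\ln f-\alpha P:mm$ up to a constant, and

$$
\tau^e=\langle m\nabla_m\mu\rangle_f=3Q-2\alpha\big(\langle mm\rangle_fP-P:\langle mmmm\rangle_f\big),\qquad F^e=-\langle\nabla\mu\rangle_f=\alpha Q:\nabla P .
$$

Throughout, $\alpha>7.5$, and $g\ge0$ is a radial Schwartz function of integral one. With $\hat g(\xi)=\int e^{-iz\cdot\xi}g\,dz$ and $a=1-\hat g$, we assume that

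$$
a(\xi)\ \text{is nondecreasing and}\ a(\xi)/|\xi|^2\ \text{is nonincreasing in }|\xi|.\tag{1.4}
$$

Every Gaussian satisfies (1.4).

We use two known facts about the homogeneous free energy $A[f]=\int f\ln f\,dm-\frac\alpha2|Q[f]|^2$.

- Its minimum $A_0$ is attained exactly at the densities $h_n=Z^{-1}e^{\eta(m\cdot n)^2}$, $n\in\mathbb S^2$. Here $\eta=\alpha S_2>0$, $Q[h_n]=S_2(nn-\frac13I)$, and $S_l$ is the $h_n$-average of the $l$-th Legendre polynomial of $m\cdot n$ [11, 23, 24].
- Its second variation at $h_n$ is nonnegative and vanishes only on infinitesimal rotations of $h_n$ [28, Section 4].

For $X\perp n$, let $\psi_X$ solve $\operatorname{div}_m(h_n\nabla_m\psi_X)=2\eta(m\cdot n)(m\cdot X)h_n$. By symmetry about $n$, there is $\gamma_1>0$ with $\langle\nabla_m\psi_X\cdot\nabla_m\psi_Y\rangle_{h_n}=\gamma_1X\cdot Y$. The coefficients of the limit system are

$$
\begin{gathered}
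\alpha_1=-\tfrac12S_4,\quad \alpha_2=-\tfrac12(S_2+\gamma_1),\quad\alpha_3=-\tfrac12(S_2-\gamma_1),\quad\alpha_4=\tfrac4{15}-\tfrac5{21}S_2-\tfrac1{35}S_4,\\
\alpha_5=\tfrac17(S_4+6S_2),\quad\alpha_6=\tfrac17(S_4-S_2),\quad\gamma_2=-S_2,\quad k_F=\tfrac\alpha3S_2^2\int|z|^2g\,dz .
\end{gathered}\tag{1.5}
$$

Kuzuu and Doi [16] and E and Zhang [9] derived (1.1) from the kinetic theory formally. Wang, Zhang and Zhang proved local well-posedness of (1.1) in [27], and they justified the limit in [28]. Their justification needs a very regular solution of (1.1) and kinetic data prepared by a Hilbert expansion. It therefore excludes defects and stops at the first singular time. Singularities do form in the simplified system [13]. For weak solutions, Liu and Wang treated the static problem [24] and the equation without the fluid [25]. See also [1] for minimizers of nonlocal energies.

With the fluid present, the difficulty is the elastic force, which is quadratic in weakly convergent quantities. For local approximations of (1.1), it was overcome in two dimensions in [14, 8, 29]. In three dimensions the energy can concentrate on curves [20]. The results there assume that the director lies in a hemisphere [21], impose axial symmetry [15], or keep a defect measure in the equation [17].

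The purpose of this paper is to pass to the limit in (1.3) in three dimensions under the energy bound alone. Put

$$
\mathcal E_\varepsilon=\frac12\|v\|_2^2+\frac1\varepsilon\int_{\mathbb T^3}\Big(\int f\ln f\,dm-\frac\alpha2Q:P-A_0\Big)dx .
$$

A *weak solution of* (1.3) is a distributional solution, with initial data, which has the following properties on bounded time intervals: $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $f\ge0$, $\int f\,dm=1$, $\sqrt f\in L^2_{t,x}H^1_m$, and for almost every $t$,

$$
\mathcal E_\varepsilon(t)+\int_0^t\!\!\int\Big(\nu|\nabla v|^2+\tfrac12\langle(D:mm)^2\rangle_f+\varepsilon^{-2}\langle|\nabla_m\mu|^2\rangle_f\Big)\le\mathcal E_\varepsilon(0).\tag{1.6}
$$

The limit director is determined only up to sign. We regard $nn$ as the unknown and define $\partial n=(\partial(nn))n$. Every term below is even in $n$. A *weak solution of the Ericksen–Leslie system* is a pair with

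$$
v\in L^\infty_tL^2_x\cap L^2_tH^1_x,\quad nn\in L^\infty_tH^1_x\cap C_tL^2_x,\quad \partial_t(nn)\in L^2_tL_x^{3/2},\quad N\in L^2_{t,x}
$$

on bounded time intervals, which satisfies in distributions, with $F$ given by (1.2),

$$
\begin{cases}
\partial_tv+v\cdot\nabla v=-\nabla p+\nu\Delta v+\nabla\cdot\sigma^L+F,\qquad\nabla\cdot v=0,\\
k_F\,\partial_l(n\times\partial_ln)=n\times(\gamma_1N+\gamma_2Dn).
\end{cases}\tag{1.7}
$$

Our main results are the following.

**Theorem 1.1.** *Let $(v^\varepsilon,f^\varepsilon)$, $\varepsilon\to0$, be global weak solutions of (1.3) with $\sup_\varepsilon\mathcal E_\varepsilon(0)<\infty$. There are a subsequence and a global weak solution $(v,n)$ of (1.7), with the coefficients (1.5), such that for every $T>0$,*

$$
v^\varepsilon\to v\ \text{ in }L^2((0,T)\times\mathbb T^3),\qquad f^\varepsilon\to h_n\ \text{ in }L^1((0,T)\times\mathbb T^3\times\mathbb S^2).
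$$

*The initial values of $v$ and $Q[h_n]$ are the weak limits of those of $v^\varepsilon$ and $Q[f^\varepsilon]$. For almost every $t$,*

$$
\tfrac12\|v(t)\|_2^2+\tfrac{k_F}2\|\nabla n(t)\|_2^2+\int_0^t\!\!\int\big(\nu|\nabla v|^2+\mathcal D\big)\le\liminf\mathcal E_\varepsilon(0),\tag{1.8}
$$

*where $\mathcal D=\alpha_1(nn:D)^2+\alpha_4|D|^2+(\alpha_5+\alpha_6)|Dn|^2+2\gamma_2N\cdot Dn+\gamma_1|N|^2\ge0$.*

*For almost every $t$, there is also a closed set $\Sigma_t$ with $\mathcal H^1(\Sigma_t)<\infty$, outside which $nn(t)\in H^2_{\rm loc}$ and $F=\nabla\cdot(\sigma^E+\frac{k_F}2|\nabla n|^2I)$.*

**Theorem 1.2.** *For every $\varepsilon>0$ and all initial data with $\mathcal E_\varepsilon(0)<\infty$, the system (1.3) has a global weak solution.*

Let $v^{\rm in}\in L^2$ be divergence free, let $n^{\rm in}n^{\rm in}\in H^1$, and take $f^{\rm in}=h_{n^{\rm in}}$. By (2.1) below, $\mathcal E_\varepsilon(0)$ tends to $\frac12\|v^{\rm in}\|_2^2+\frac{k_F}2\|\nabla n^{\rm in}\|_2^2$. Thus the two theorems apply to every initial state of finite energy, including states with point defects.

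We do not prove uniqueness of the limit, nor that $F$ is the divergence of the Ericksen stress across $\Sigma_t$. The latter is a stationarity property, and stationarity can be lost under weak limits even for harmonic maps [4].

The idea of the proof is that a curve has zero $H^1$ capacity, so a viscous fluid cannot balance a force carried by it. This is a concentration-cancellation in the sense of DiPerna and Majda [6]. The curves move, and their thickness is unknown and need not be uniform. Moreover, the test functions must remain bounded and divergence free. We meet these requirements by an iteration over scales which uses the energy density itself as a density of Stokeslets. The proof of Theorem 1.2 adapts the propagation of compactness of Lions and Masmoudi [22].

Section 2 draws uniform bounds from the energy law. In Section 3 we rewrite the relation between $Q$ and $P$ as a nonlocal Ginzburg–Landau equation and study its solutions. Section 4 removes the concentration from the force. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

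## 2. Basic energy-dissipation law

For a symmetric traceless matrix $P$, set

$$
\Phi(P)=\frac1\alpha\ln\int e^{\alpha P:mm}dm,\qquad f_P=e^{\alpha P:mm-\alpha\Phi(P)},\qquad V(P)=\frac{A[f_P]-A_0}\alpha .
$$

Then $\Phi'(P)=Q[f_P]$ commutes with $P$, and $\Phi''>0$. Let $d(P)$ be the distance from $P$ to the manifold $\mathcal N=\{Q[h_n]:n\in\mathbb S^2\}$. All values of $P$ and $Q$ below lie in the unit ball.

**Lemma 2.1.** *The map $\Phi'$ is the identity on $\mathcal N$, and $\Phi''$ has norm $\theta<1$ on the normal spaces of $\mathcal N$. Moreover,*

$$
A[f]-A_0\ge c\,d(Q[f])^2,\qquad c\,d^2\le V\le Cd^2,\qquad V'(P)=\Phi''(P)\big(P-\Phi'(P)\big).
$$

*Proof.* Let $W(P)=\frac12|P|^2-\Phi(P)$. Nonnegativity of the entropy of $f$ relative to $f_{Q[f]}$ gives $A[f]\ge\alpha W(Q[f])$. A calculation gives $A[f_P]=\alpha(W-\frac12|W'|^2)(P)$. Hence $\alpha\min W=A_0$, the minimum set of $W$ is $\mathcal N$, and $V'$ is as stated.

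Let $B$ be a unit eigenvector of $\Phi''(Q[h_n])$ with eigenvalue $s>0$. The second variation of $A$ in the direction $h_n(B:mm-\langle B:mm\rangle_{h_n})$ equals $s(1-s)/\alpha$. So $s\le1$, with equality only if $B$ is tangent to $\mathcal N$. It follows that $W-\min W$ is comparable to $d^2$.

Finally, $W(\Phi'(P))-\min W\le V(P)\le W(P)-\min W$. Since $\Phi'$ is bi-Lipschitz on the unit ball and fixes $\mathcal N$, we have $d(\Phi'(P))\ge c\,d(P)$. ∎

For a weak solution of (1.3), define

$$
q=\Phi'(P),\qquad H=\frac{Q-q}\varepsilon,\qquad\chi=\frac2\varepsilon\Big(\sqrt{f/f_P}-1\Big),\qquad e=|\nabla P|^2+\frac{d(P)^2}\varepsilon .
$$

**Proposition 2.2.** *Under the assumptions of Theorem 1.1, the following quantities are bounded on $(0,T)$, uniformly in $\varepsilon$:*

$$
\sup_t\int e\,dx,\quad\|v\|_{L^\infty_tL^2_x\cap L^2_tH^1_x},\quad\|\chi\|_{L^2_{t,x}H^1_m},\quad\|H\|_{L^2_{t,x}},\quad\|\partial_tP\|_{L^2_tL^{3/2}_x}.
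$$

*Proof.* By Plancherel's theorem,

$$
\mathcal E_\varepsilon=\frac12\|v\|_2^2+\frac1\varepsilon\int(A[f]-A_0)\,dx+\frac\alpha{2\varepsilon}\sum_\xi a(\delta\xi)|\hat Q(\xi)|^2 .\tag{2.1}
$$

We have $0\le a\le1$ and $|\xi|^2\hat g^2\le Ca$. Thus (1.6) and Lemma 2.1 give $\|\nabla P\|_2\le C$ and $\|Q-P\|_2+\|d(Q)\|_2\le C\delta$. This bounds $\int e$.

Next, $\varepsilon^{-1}\sqrt f\,\nabla_m\mu=\sqrt{f_P}\,\nabla_m\chi$, and $f_P$ is bounded above and below. Put $u=\sqrt{f/f_P}$ and $\bar u=\langle u\rangle_{f_P}\in[0,1]$. Poincaré's inequality gives

$$
\langle(u-1)^2\rangle_{f_P}=2(1-\bar u)\le2(1-\bar u^2)\le C\langle|\nabla_mu|^2\rangle_{f_P}.
$$

So (1.6) bounds $\chi$. It also bounds $H$, because

$$
H=\frac12\int mm\,\chi\,\big(f_P+\sqrt{ff_P}\big)\,dm .\tag{2.2}
$$

Testing the kinetic equation with $mm$ gives $\partial_tQ+\nabla\cdot(vQ)=R$, where $|R|\le C(|\nabla v|+\|\chi\|_{H^1_m})$. Therefore

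$$
\partial_tP=g_\varepsilon*(R-v\cdot\nabla P)-\nabla g_\varepsilon*\big(v(Q-P)\big).
$$

This is bounded in $L^2_tL^{3/2}_x$, since $v$ is bounded in $L^2_tL^6_x$ and $\|\nabla g_\varepsilon\|_1\le C/\delta$. In particular, $P$ is continuous in time with values in $C^1$. ∎

Since $q:\nabla P=\nabla\Phi(P)$ is a gradient, the momentum equation becomes

$$
\partial_tv+\nabla\cdot(vv)+\nabla p=\nabla\cdot S+\alpha H:\nabla P,\tag{2.3}
$$

with a new pressure and

$$
S=\nu\nabla v+\tfrac12D:\langle mmmm\rangle_f+\int m\nabla_m\chi\,\sqrt{ff_P}\,dm .
$$

The stress $S$ is bounded in $L^2_{t,x}$. The force $H:\nabla P$ is only bounded in $L^2_tL^1_x$.

## 3. A new formulation and a monotonicity formula

In this section time is frozen, and functions on $\mathbb T^3$ are extended periodically. Note that $e\le C/\varepsilon$. Define

$$
\beta(z)=\frac1{4\pi}\int_{|y|>|z|}\Big(\frac1{|z|}-\frac1{|y|}\Big)g(y)\,dy,\qquad G=-\beta-z\cdot\nabla\beta .
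$$

The kernels $\beta$, $\nabla\beta$ and $G$ are integrable and have finite moments of all orders. We have $\hat\beta=a/|\xi|^2$ and $\hat G=\xi\cdot\nabla a/|\xi|^2$. Hence (1.4) says that

$$
0\le\hat G\le2\hat\beta .\tag{3.1}
$$

We rescale $\beta$ and $G$ in the same way as $g$. The identity $P=g_\varepsilon*(q+\varepsilon H)$ then takes the form

$$
-\nabla\cdot(\beta_\varepsilon*\nabla q)+\frac{P-q}\varepsilon=g_\varepsilon*H,\qquad\text{where}\quad(P-q):\nabla q=\nabla V(P).\tag{3.2}
$$

This is a nonlocal Ginzburg–Landau equation with right side in $L^2$. The next lemma is an analogue of the monotonicity formula for penalized harmonic maps [2]. Set

$$
\phi_{x,r}(y)=\big(1+|y-x|^2/r^2\big)^{-4},\qquad\Theta(x,r)=\frac1r\int_{\mathbb R^3}\phi_{x,r}\,e\,dy .
$$

**Lemma 3.1.** *For $\delta\le r\le R\le1$, we have $\Theta(x,r)\le C\big(\Theta(x,R)+R\|H\|_2^2\big)$, where $C$ depends only on $\alpha$ and $g$.*

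*Proof.* Take $x=0$, integrate over $\mathbb R^3$, and omit the index $\varepsilon$ on kernels. Write $\phi=\phi_{0,r}$, $u_l=\partial_lq$ and $J=\int\phi e$. Let Err denote any quantity bounded by $C\delta J/r$.

We have $\phi(y')\le C(1+|y-y'|/\delta)^8\phi(y)$. Consequently, for $\Gamma\in\{g,\beta,G\}$ and $|\zeta|+r|\nabla\zeta|\le C\phi^{1/2}$,

$$
\|\zeta\,\Gamma*u-\Gamma*(\zeta u)\|_{L^2(\mathbb R^3)}\le C\delta r^{-1}J^{1/2}.\tag{3.3}
$$

Define

$$
\mathcal I(r)=\int\phi\Big(\tfrac12u_l:\beta*u_l+\varepsilon^{-1}V(P)\Big).
$$

Then $\mathcal I\le CJ$. Conversely, use $\nabla P=g*u+\varepsilon\nabla g*H$, the inequality $\hat g^2\le C\hat\beta$, Lemma 2.1, and (3.3) with $\zeta=\phi^{1/2}$. They give $J\le C(\mathcal I+\varepsilon\|H\|_2^2)+\mathrm{Err}$. So for a fixed large $K_0$,

$$
J\le C(\mathcal I+\varepsilon\|H\|_2^2)\qquad\text{if }r\ge K_0\delta.\tag{3.4}
$$

Let $Y=y\phi$, so that $|\nabla^2Y|\le C\phi/r$. Integrating by parts and using that $\nabla\beta$ is odd, we obtain

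$$
\begin{aligned}
\int\beta*u_l:\partial_l(Y_ju_j)={}&\int\big(\partial_lY_j\,u_j:\beta*u_l-(\nabla\cdot Y)\,u_l:\beta*u_l\big)\\
&-\frac12\iint(Y(y)-Y(y'))\cdot\nabla\beta(y-y')\,u_l(y):u_l(y').
\end{aligned}
$$

Let $b$ be the decaying radial function with $\nabla b=z\beta$. Then $z_i\partial_j\beta=\partial_i\partial_jb-\delta_{ij}\beta$ and $\Delta b=2\beta-G$. By Taylor's formula, the last term above equals

$$
\frac12\int\big((\nabla\cdot Y)\,u_l:\beta*u_l-\partial_iY_j\,u_l:\partial_i\partial_jb*u_l\big)+\mathrm{Err}.
$$

Put $B_i=b*u_i$. Since $u$ is a gradient,

$$
u_l:\partial_i\partial_jb*u_l-u_j:\Delta b*u_i=\partial_j(u_l:\partial_lB_i)-\partial_l(u_j:\partial_lB_i).
$$

As $\nabla B_i=(z\beta)*u_i$, this difference contributes only Err when integrated against $\partial_iY_j$.

Now multiply (3.2) by $Y\cdot\nabla q$ and use $\nabla\cdot Y=3\phi-r\partial_r\phi$. The preceding identities give

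$$
3\mathcal I-r\mathcal I'=\frac12\int\partial_iY_j\,u_j:G*u_i+O\big(r\|H\|_2J^{1/2}\big)+\mathrm{Err}.
$$

We have $\partial_iY_j=\phi\delta_{ij}-\zeta_i\zeta_j$ with $\zeta=\sqrt8\,r^{-1}y(1+|y|^2/r^2)^{-5/2}$. By (3.1) and (3.3), the first term on the right is at most $\int\phi\,u_l:\beta*u_l+\mathrm{Err}\le2\mathcal I+\mathrm{Err}$. Hence

$$
\mathcal I-r\mathcal I'\le Cr\|H\|_2J^{1/2}+C\delta J/r .
$$

By (3.4), the function $\mathcal Y=(\mathcal I+\varepsilon\|H\|_2^2)/r$ satisfies, for $K_0\delta\le r\le R$,

$$
-\mathcal Y'\le C\big(\delta r^{-2}+(rR)^{-1/2}\big)\mathcal Y+C\big((R/r)^{1/2}+\varepsilon r^{-2}\big)\|H\|_2^2 .
$$

Gronwall's inequality proves the lemma for $r\ge K_0\delta$. The remaining range follows because $\phi_{x,r}$ increases with $r$. ∎

**Proposition 3.2.** *Suppose that $\int e\le E$ and $\|H\|_2\le\Lambda$, where $\Lambda\ge1$. There are positive constants $c,C,r_0,\varepsilon_0$, depending only on $E,\Lambda,\alpha,g$, such that for $\varepsilon\le\varepsilon_0$ there is a $1$-Lipschitz function $\rho:\mathbb T^3\to(0,1]$ with*

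$$
\int_{B_r(x)}e\le Cr\qquad(0<r\le1),\tag{3.5}
$$

$$
\int_{B_r(x)}e\ge cr\qquad(C\rho(x)\le r\le r_0),\tag{3.6}
$$

$$
\int_{\mathbb T^3}\rho^2|\nabla^2P|^2\le C.\tag{3.7}
$$

*Proof.* **Step 1. The regularity scale.** The bound (3.5) follows from Lemma 3.1 with $R=1$ when $r\ge\delta$, and from $e\le C/\varepsilon$ when $r<\delta$.

We shall choose $\sigma$ small, then $K$ large, then $\vartheta$ small, all depending only on $\alpha$ and $g$. Put $r_0=\vartheta/\Lambda^2$ and

$$
\rho(x)=\max\Big(\{K\delta\}\cup\{R-|x-y|:\ \delta\le R\le r_0,\ \Theta(y,R)\le\vartheta\}\Big).
$$

If $\rho(x)<r\le r_0$, then $\Theta(x,r)>\vartheta$. By (3.5) and periodicity, $\Theta(x,r)\le r^{-1}\int_{B_{Mr}(x)}e+CM^{-5}$ for $M\ge1$. Taking $M$ large proves (3.6).

In the rest of the proof, constants depend only on $\alpha,g,\sigma,K$. Suppose that $\rho(x)>K\delta$. Lemma 3.1 gives $\Theta(z,r)\le C\vartheta$ for $z\in B_{\rho(x)}(x)$ and $\delta\le r\le\rho(x)$. Since $|\nabla P|\le C/\delta$, it follows that for these $z$,

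$$
d(P(z))\le C\vartheta^{1/5}\le\sigma,\qquad\frac1r\int_{B_r(z)}|\nabla P|^2\le C\vartheta^{2/3}\quad(0<r\le\rho(x)).\tag{3.8}
$$

**Step 2. The distance to $\mathcal N$.** Let $p$ and $p'$ be nearest points of $\mathcal N$ to $P(x)$ and $P(y)$. Write $P(x)-p=d(P(x))\,\mathbf e$, where $\mathbf e$ is a unit normal at $p$. Smoothness of $\mathcal N$ gives $(p'-p):\mathbf e\le C|p'-p|^2$. Lemma 2.1 gives $|q(y)-p'|\le\theta d(P(y))+Cd(P(y))^2$. Hence

$$
(q(y)-p):\mathbf e\le\theta d(P(y))+Cd(P(y))^2+C|P(y)-P(x)|^2 .
$$

We average in $y$ and use $P=g_\varepsilon*(q+\varepsilon H)$. With $d=d(P)$, this yields

$$
d\le(\theta+C\sigma)\,g_\varepsilon*d+Cg_\varepsilon*(d^21_{\{d>\sigma\}})+C\int g_\varepsilon(z)|P(\cdot+z)-P|^2dz+\varepsilon g_\varepsilon*|H| .
$$

Since $\rho(x)\le\rho(y)(1+|x-y|/(K\delta))$, convolution with $g_\varepsilon$ has norm at most $1+C/K$ on $L^2(\rho^2dx)$. The last two constants $C$ multiplying $\sigma$ and $1/K$ depend only on $\alpha$ and $g$. So we can choose $\sigma$ and $K$ with $(\theta+C\sigma)(1+C/K)<1$. By (3.8), $\rho=K\delta$ on $\{d>\sigma\}$. Thus

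$$
\varepsilon^{-1}\|\rho\,d(P)\|_2\le C\big(\|\rho|\nabla P|^2\|_2+\Lambda+E^{1/2}\big).
$$

Now $|Q-P|\le\varepsilon|H|+Cd(P)$. Also $\Delta P=\varepsilon^{-1}\Gamma_\varepsilon*(Q-P)$, where $\hat\Gamma=-\hat g/\hat\beta$ is a Schwartz function. Integration by parts gives $\|\rho\nabla^2P\|_2\le C(\|\rho\Delta P\|_2+\|\nabla P\|_2)$. We conclude that

$$
\int\rho^2|\nabla^2P|^2\le C\Big(\int\rho^2|\nabla P|^4+\Lambda^2+E\Big).\tag{3.9}
$$

**Step 3. Absorption.** We use Hedberg's interpolation [12] to absorb the quartic term, as is done for approximate harmonic maps [26]. Let $\rho(x)>K\delta$ and $B=B_{\rho(x)/8}(x)$. Let $\mathcal M$ be the maximal function of $1_{2B}|\nabla^2P|$. By (3.8), for $z\in B$ and $r\le\rho(x)/8$,

$$
|\nabla P(z)|\le Cr\mathcal M(z)+C\vartheta^{1/3}/r .
$$

Optimizing in $r$ gives $|\nabla P|^4\le C\vartheta^{2/3}(\mathcal M^2+\rho^{-2}|\nabla P|^2)$ on $B$.

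Since $\rho$ is $1$-Lipschitz, we can cover $\{\rho>K\delta\}$ by such balls whose doubles have bounded overlap. On $\{\rho=K\delta\}$, we have $\rho^2|\nabla P|^4\le C|\nabla P|^2$. Therefore

$$
\int\rho^2|\nabla P|^4\le C\vartheta^{2/3}\int\rho^2|\nabla^2P|^2+CE .
$$

All these integrals are finite because $P$ is smooth. For small $\vartheta$, (3.9) gives (3.7). ∎

## 4. Cancellation of the concentrated force

By Proposition 2.2, we may pass to a subsequence such that $P\to Q_0$ in $C([0,T];L^2)$ and $H\rightharpoonup H_0$ in $L^2_{t,x}$.

**Proposition 4.1.** *For every smooth divergence-free field $\varphi$ on $[0,T]\times\mathbb T^3$,*

$$
\iint\varphi\cdot(H:\nabla P)\longrightarrow\iint\varphi\cdot(H_0:\nabla Q_0).
$$

*Proof.* Since the forces are bounded in $L^2_tL^1_x$, we may assume that $\varphi$ is compactly supported in time in $(0,T)$, and that $|\varphi|\le1$.

**Step 1. Good times.** Fix $\Lambda\ge1$ and let $\mathcal G=\{t\in(0,T):\|H(t)\|_2\le\Lambda\}$. For $t\in\mathcal G$, let $\rho(\cdot,t)$ be the function of Proposition 3.2. It is upper semicontinuous in $t$ by its definition.

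Let $\omega_\tau$ be a standard mollifier in time, and put

$$
\mathcal G'=\{t\in(0,T):\ \omega_\tau*1_{(0,T)\setminus\mathcal G}(t)\le\tfrac12\ \text{ for all }\tau>0\}.
$$

Chebyshev's inequality and the maximal inequality give

$$
|(0,T)\setminus\mathcal G'|\le C\Lambda^{-2},\tag{4.1}
$$

with $C$ independent of $\Lambda$. In Steps 2–4, constants may depend on $\Lambda$ and $\varphi$, but not on $\varepsilon$ or on the indices.

**Step 2. Construction of the test function.** Put

$$
r_j=\exp(-j^4),\quad L_j=\ln(r_j/r_{j+1})\sim4j^3,\quad\tau_j=r_j^{8/5},\quad e_j=\omega_{\tau_j}*(1_{\mathcal G}\,e).
$$

At each time, both $e_j$ and $\tau_j|\partial_te_j|$ satisfy (3.5).

Choose a smooth cutoff $\xi$ supported in $B_1$ and equal to one on $B_{1/2}$. Define a truncated, regularized Stokeslet (compare [3]) by

$$
\mathsf S_j=L_j^{-1}(I\Delta-\nabla^2)\Big[\xi(x/r_j)\sqrt{|x|^2+r_{j+1}^2}\Big].
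$$

This symmetric matrix has divergence-free columns and is supported in $B_{r_j}$. It satisfies

$$
|\nabla^l\mathsf S_j|\le\frac C{L_j(|x|+r_{j+1})^{1+l}}\quad(l=0,1),\qquad\mathsf S_j\ge\frac I{L_j\sqrt{|x|^2+r_{j+1}^2}}\quad\text{on }B_{r_j/2}.\tag{4.2}
$$

By (3.5), we can fix $c_*>0$ such that $c_*|\mathsf S_j|*e_j\le1$. The matrix $A_j=c_*\mathsf S_j*e_j$ then satisfies

$$
(m_j-CL_j^{-1})I\le A_j\le I,\qquad m_j:=\frac{c_*}{L_j}\int_{B_{r_j/2}}\frac{e_j(x-y,t)}{\sqrt{|y|^2+r_{j+1}^2}}\,dy\in[0,1].
$$

For large $j_0$, define

$$
\varphi_{j_0}=\varphi,\qquad w_j=c_*\mathsf S_j*(e_j\varphi_j),\qquad\varphi_{j+1}=\varphi_j-w_j .
$$

These fields are smooth and divergence free. They vanish outside the time support of $\varphi$. We claim that

$$
|\varphi_j|\le2,\qquad|\nabla\varphi_j|\le r_j^{-1},\qquad|\partial_t\varphi_j|\le\tau_j^{-1}.\tag{4.3}
$$

Assume (4.3) up to index $j$. Then (3.5) and (4.2) give

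$$
|w_j-A_j\varphi_j|\le CL_j^{-1},\qquad|\nabla w_j|\le C(L_jr_{j+1})^{-1},\qquad|\partial_tw_j|\le C\tau_j^{-1}.
$$

In particular,

$$
|\varphi_{j+1}|\le(1-m_j)|\varphi_j|+CL_j^{-1}.\tag{4.4}
$$

Since $\sum_{j\ge j_0}L_j^{-1}\le Cj_0^{-2}$, the induction closes for large $j_0$.

**Step 3. The corrections see almost no force.** The kernel $|\nabla\mathsf S_j|*|\nabla\mathsf S_j|$ is supported in $B_{2r_j}$ and is bounded by $CL_j^{-2}(|x|+r_{j+1})^{-1}$. Together with (3.5), this gives, at each time,

$$
\|\nabla w_j\|_2^2\le C\int e_j\,\big(|\nabla\mathsf S_j|*|\nabla\mathsf S_j|*e_j\big)\le CL_j^{-1}.
$$

The fields $w_j$ and $\tau_j\partial_tw_j$ are bounded by $C$ in $L^\infty_x$ and by $Cr_j^2$ in $L^1_x$. Thus

$$
\|w_j\|_2\le Cr_j,\qquad\|\partial_tw_j\|_{6/5}\le Cr_j^{5/3}\tau_j^{-1}=Cr_j^{1/15}.
$$

So $\varphi_j$ converges in $L^\infty_tL^2_x$ to a field $\varphi_\infty$ with $|\varphi_\infty|\le2$ and $\|\varphi_\infty-\varphi\|_{L^\infty_tL^2_x}\le Cr_{j_0}$.

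Test (2.3) with $w_j$ and sum over $j$. Since $v$ is bounded in $L^2_tL^6_x$, and $S$ and $vv$ are bounded in $L^1_tL^2_x$, we get

$$
\Big|\iint(\varphi-\varphi_\infty)\cdot(H:\nabla P)\Big|\le C\sum_{j\ge j_0}\big(L_j^{-1/2}+r_j^{1/15}\big)\le Cj_0^{-1/2}.\tag{4.5}
$$

**Step 4. The new test function is small where high frequencies live.** Let $P^{(r)}$ be the spatial mollification of $P$ at scale $r$, and put $\pi_k=\nabla P^{(r_{k+1})}-\nabla P^{(r_k)}$. We claim that

$$
\big\||\varphi_\infty|\,\pi_k\big\|_{L^2(\mathcal G'\times\mathbb T^3)}\le Ck^{-2}\qquad(k\ge2j_0).\tag{4.6}
$$

We have $\|\pi_k(t)\|_2\le C$. For $t'\in\mathcal G$, the Lipschitz property of $\rho$ and (3.7) give

$$
\int_{\{\rho\ge r_k^{0.99}\}}|\pi_k(t')|^2\le Cr_k^2\int_{\{\rho\ge r_k^{0.99}/2\}}|\nabla^2P(t')|^2\le Cr_k^{0.02}.\tag{4.7}
$$

Let $\mathcal J_k$ be the set of $j$ with $0.96k^4\le j^4<(j+1)^4\le0.98k^4$. It has at least $ck$ elements, all between $k/2$ and $k$.

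The bound for $\partial_tP$ and Young's inequality give $\|\partial_t\pi_k\|_{L^2_{t,x}}\le Cr_{k+1}^{-3/2}$. For $j\in\mathcal J_k$, we have $\tau_j\le r_k^{1.536}$. Therefore

$$
\int_0^T\!\!\int_0^T\omega_{\tau_j}(t-t')\|\pi_k(t)-\pi_k(t')\|_2^2\,dt'dt\le C\tau_j^2r_{k+1}^{-3}\le Cr_k^{0.02}.\tag{4.8}
$$

Consider $t\in\mathcal G'$ in the time support of $\varphi$. Then $\omega_{\tau_j}*1_{\mathcal G}(t)\ge\frac12$. Define

$$
p_j(x,t)=\int_{\mathcal G}\omega_{\tau_j}(t-t')\,1_{\{\rho(x,t')<r_k^{0.99}\}}\,dt' .
$$

Suppose first that $p_j(x,t)\ge\frac14$ for every $j\in\mathcal J_k$. For these $j$ we have $r_{j+1}\ge r_k^{0.98}$. So (3.6) gives $\int_{B_r(x)}e_j\ge cr$ for $r_{j+1}\le r\le r_j/2$. Integrating over these radii gives $m_j(x,t)\ge c$. By (4.4),

$$
|\varphi_\infty(x,t)|\le2(1-c)^{ck}+C\sum_{j\ge k/2}L_j^{-1}\le Ck^{-2}.
$$

Such points contribute at most $Ck^{-2}$ to the norm in (4.6).

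Suppose instead that $p_j(x,t)<\frac14$ for some $j\in\mathcal J_k$. Then the times $t'\in\mathcal G$ with $\rho(x,t')\ge r_k^{0.99}$ have weight at least $\frac14$. Hence

$$
|\pi_k(x,t)|^2\le8\int_{\mathcal G}\omega_{\tau_j}(t-t')\Big(|\pi_k(x,t)-\pi_k(x,t')|^2+1_{\{\rho(x,t')\ge r_k^{0.99}\}}|\pi_k(x,t')|^2\Big)dt' .
$$

By (4.7) and (4.8), the integral of $|\pi_k|^2$ over all such points is at most $Ckr_k^{0.02}$. This proves (4.6).

**Step 5. Passage to the limit.** Put $r=r_{2j_0}$, so that $\nabla P=\nabla P^{(r)}+\sum_{k\ge2j_0}\pi_k$. We use (4.5), sum (4.6), and apply (4.1) to the remaining times. This gives

$$
\Big|\iint\varphi\cdot(H:\nabla P)-\iint\varphi_\infty\cdot(H:\nabla P^{(r)})\Big|\le C_\Lambda j_0^{-1/2}+C\Lambda^{-1},
$$

where the last constant is independent of $\Lambda$.

As $\varepsilon\to0$, $\nabla P^{(r)}\to\nabla Q_0^{(r)}$ strongly in $L^2_{t,x}$. As $j_0\to\infty$, $\nabla Q_0^{(r)}\to\nabla Q_0$ strongly. Also $|\varphi_\infty-\varphi|\nabla Q_0\to0$ in $L^2_{t,x}$ as $j_0\to\infty$, uniformly in $\varepsilon$, because $\varphi_\infty-\varphi$ is bounded and is $O(r_{j_0})$ in $L^2$. Let $\varepsilon\to0$, then $j_0\to\infty$, and finally $\Lambda\to\infty$. The proposition follows. ∎

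## 5. The small Deborah number limit

This section proves Theorem 1.1. We work on $(0,T)$ and take a diagonal subsequence as $T\to\infty$. We write $\langle\cdot\rangle=\langle\cdot\rangle_{h_n}$.

**Step 1. Compactness.** By Proposition 2.2, $Q_0\in L^\infty_tH^1_x$ takes values in $\mathcal N$, and $\partial_tQ_0\in L^2_tL^{3/2}_x$. Write $Q_0=S_2(nn-\frac13I)$. Along a subsequence, $f_P\to h_n$ boundedly almost everywhere, and $\chi\rightharpoonup\chi_0$ in $L^2_{t,x}H^1_m$.

Since $\sqrt f-\sqrt{f_P}=\frac\varepsilon2\sqrt{f_P}\,\chi$, we get $\sqrt f\to\sqrt{h_n}$ in $L^2$. By (2.2), $H_0=\langle mm\,\chi_0\rangle$. The Aubin–Lions lemma, applied to (2.3), gives strong convergence of the velocities in $L^2_{t,x}$. From now on $v$ denotes their limit.

**Step 2. The Leslie stress.** These convergences allow us to pass to the limit in the kinetic equation:

$$
(\partial_t+v\cdot\nabla)h_n+\operatorname{div}_m\big(h_n(I-mm)\kappa m\big)=\operatorname{div}_m(h_n\nabla_m\chi_0).
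$$

We have $\kappa=D-\Omega$ and $(I-mm)Dm=\frac12\nabla_m(D:mm)$. By the chain rule, the transport and rotation terms add up to $2\eta(m\cdot n)(m\cdot N)h_n$. Therefore

$$
\nabla_m\chi_0=\nabla_m\big(\psi_N+\tfrac12D:mm\big).\tag{5.1}
$$

In particular, $N\in L^2_{t,x}$.

Let $B$ be symmetric, $B'$ antisymmetric, and $X\perp n$. Integration by parts on the sphere and the equation for $\psi_X$ give

$$
\langle m\nabla_m\psi_X\rangle:B=-S_2X\cdot Bn,\qquad\langle m\nabla_m\psi_X\rangle:B'=\gamma_1X\cdot B'n .\tag{5.2}
$$

For the first identity, differentiate $\langle mm\rangle=S_2nn+\frac13(1-S_2)I$ with respect to $n$ in the direction $X$. For the second, use the equation for $\psi_{B'n}$. Thus $\langle m\nabla_m\psi_N\rangle=\alpha_2nN+\alpha_3Nn$.

It follows that the weak limit of $S$ is

$$
\nu\nabla v+\langle mm\rangle D-\tfrac12D:\langle mmmm\rangle+\alpha_2nN+\alpha_3Nn .
$$

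The fourth moment of an axially symmetric density satisfies

$$
\begin{aligned}
D:\langle mmmm\rangle={}&S_4(nn:D)nn+\tfrac{S_2-S_4}7\big(2n(Dn)+2(Dn)n+(nn:D)I\big)\\
&+2\big(\tfrac{S_4}{35}-\tfrac{2S_2}{21}+\tfrac1{15}\big)D .
\end{aligned}
$$

Hence the limit of $S$ is $\nu\nabla v+\sigma^L$, with the coefficients (1.5), up to a multiple of $I$.

**Step 3. The momentum equation.** For $X\perp n$, (5.1) and (5.2) yield

$$
X\cdot H_0n=\langle(m\cdot n)(m\cdot X)\chi_0\rangle=-\frac{\langle\nabla_m\psi_X\cdot\nabla_m\chi_0\rangle}{2\eta}=-\frac{X\cdot(\gamma_1N+\gamma_2Dn)}{2\eta}.\tag{5.3}
$$

Since $\eta=\alpha S_2$, this gives $\alpha H_0:\partial_iQ_0=2\eta\,\partial_in\cdot H_0n=F_i$. Proposition 4.1 now allows us to pass to the limit in (2.3), including its initial condition. We obtain the first equation of (1.7).

**Step 4. The director equation.** Take the matrix commutator of (3.2) with $q$. The term $P-q$ drops out. For a scalar test function $\phi$,

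$$
\iint\partial_l\phi\,[\beta_\varepsilon*\partial_lq,q]+\iint\phi\,[\beta_\varepsilon*\partial_lq,\partial_lq]=\iint\phi\,[g_\varepsilon*H,q].
$$

In the second term, antisymmetry lets us replace $\phi(x)$ by $\frac12(\phi(x)-\phi(y))$ under the convolution. So this term is $O(\delta)$. In the limit,

$$
-\hat\beta(0)\,\partial_l[\partial_lQ_0,Q_0]=[H_0,Q_0],\qquad\hat\beta(0)=\tfrac16\int|z|^2g .
$$

Equivalently, $-\hat\beta(0)S_2\,\partial_l(n\times\partial_ln)=n\times H_0n$. By (5.3), this is the second equation of (1.7), with $k_F=2\alpha S_2^2\hat\beta(0)$.

**Step 5. Energy and regularity.** Apply Fatou's lemma to (2.1), and weak lower semicontinuity to the dissipation in (1.6). This gives (1.8) with

$$
\mathcal D=\tfrac12\langle(D:mm)^2\rangle+\langle|\nabla_m\chi_0|^2\rangle .
$$

By Step 2, this is the stated expression for $\mathcal D$.

For almost every $t$, Fatou's lemma gives a further subsequence along which $\|H(t)\|_2$ is bounded. We may assume that $\rho(\cdot,t)$ converges uniformly to some $\rho_0$, and that $e(t)\,dx$ converges to a finite measure. Let $\Sigma_t=\{\rho_0=0\}$.

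By (3.6), the limit measure has lower one-dimensional density at least $c$ on $\Sigma_t$. So $\mathcal H^1(\Sigma_t)<\infty$. By (3.7), $Q_0(t)\in H^2_{\rm loc}$ outside $\Sigma_t$. There the director equation gives

$$
F_i=-k_F\,\partial_in\cdot\Delta n=\big(\nabla\cdot(\sigma^E+\tfrac{k_F}2|\nabla n|^2I)\big)_i .
$$

This completes the proof of Theorem 1.1. ∎

## 6. Global weak solutions of the Doi–Onsager equation

This section proves Theorem 1.2. Here $\varepsilon$ is fixed, and constants may depend on it.

**Step 1. Approximate solutions.** Let $J_i$ be convolution with an even nonnegative mollifier at scale $1/i$, and put $\tilde v=J_iv$. Replace $v$ by $\tilde v$ in the kinetic equation, and replace the momentum equation by

$$
\partial_tv+\tilde v\cdot\nabla v+\nabla p=\nu\Delta v+J_i\big(\nabla\cdot\mathcal A+\varepsilon^{-1}F^e\big),\qquad\mathcal A=\tfrac12\tilde D:\langle mmmm\rangle_f+\varepsilon^{-1}\tau^e .
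$$

Approximate the initial data strongly by smooth data with $f>0$, $\int f\,dm=1$ and convergent energy.

Given $(\tilde v,P)$, the kinetic equation is a linear parabolic equation on the sphere along each trajectory of $\tilde v$. It preserves smoothness, positivity and mass. Since $J_i$ and $g_\varepsilon*$ are smoothing, a contraction argument for $(v,Q)$ in $C_tL^2_x$ gives a local smooth solution $(v_i,f_i)$.

This solution satisfies (1.6) with equality, with $\tilde D$ in place of $D$. All spatial derivatives of $\tilde v_i$ and $P_i$ therefore stay bounded, and the solution is global. Along a subsequence, $v_i\to v$ in $L^3_{t,x}$ and $P_i\to P$ in $C_tC^1_x$ on bounded time intervals.

The probability measures on $\mathbb S^2$ form a compact subset of $H^{-2}(\mathbb S^2)$. Let $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and scalar product of $H^{-3}(\mathbb S^2)$. Pass to the Young measure of $(\tilde\kappa_i,f_i)$. We denote averages by a bar and fluctuations by a prime, and put $\Xi=\overline{\|f'\|^2}$. We shall show that $\Xi=0$.

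**Step 2. Oscillations of the velocity gradient.** We claim that

$$
\overline{|\kappa'|^2}\le C(1+|\nabla v|^2)\,\Xi .\tag{6.1}
$$

Truncate $\mathcal A_i$ at slowly increasing levels and pass to a subsequence. This gives $\mathcal A_i=\bar{\mathcal A}+\mathcal A_i^1+\mathcal A_i^2$, where $\mathcal A_i^1\rightharpoonup0$ in $L^2$, the functions $|\mathcal A_i^1|^2$ are equi-integrable, and $\mathcal A_i^2\to0$ in $L^{3/2}$.

Let $z_i$ solve the nonstationary Stokes system with force $J_i\nabla\cdot\mathcal A_i^1$ and zero initial data. The map from stress to velocity gradient is bounded on $L^p_{t,x}$ for $1<p<\infty$. Hence $|\nabla z_i|^2$ is equi-integrable, and $z_i\to0$ in $L^2$. The other forcing terms give strongly convergent contributions, so $\nabla(v_i-z_i)\to\nabla v$ in $L^{3/2}$.

Test the equation for $z_i$ with $\phi z_i$, where $\phi\ge0$ is a test function. The pressure is bounded in $L^2$, and the commutator of $J_i$ with $\phi$ tends to zero. Using also Jensen's inequality, we find

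$$
\limsup_i\iint\phi\big(\nu|\nabla J_iz_i|^2+\mathcal A_i^1:\nabla J_iz_i\big)\le0 .
$$

The integrands are equi-integrable, so $\nu\overline{|\kappa'|^2}+\overline{\mathcal A:\kappa'^T}\le0$ almost everywhere.

Since $\overline{\kappa'}=0$, we may replace $\mathcal A$ here by $\mathcal A(\kappa,f)-\mathcal A(\bar\kappa,\bar f)$. This difference is $\frac12D':\langle mmmm\rangle_f$ plus a term bounded by $C(1+|\nabla v|)\|f'\|$. The first term has a nonnegative product with $\kappa'^T$. The Cauchy–Schwarz inequality now proves (6.1).

**Step 3. Propagation of compactness.** For a matrix $C_0$, put $\mathcal B(C_0)f=-\operatorname{div}_m(f(I-mm)C_0m)$. The kinetic equation is

$$
(\partial_t+\tilde v_i\cdot\nabla)f_i=\varepsilon^{-1}\Delta_mf_i+\mathcal B\big(\tilde\kappa_i+2\alpha\varepsilon^{-1}P_i\big)f_i .
$$

Since $\mathcal B(C_0)$ is a scalar first-order operator with smooth coefficients,

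$$
\|\mathcal B(C_0)f\|\le C|C_0|\,\|f\|_{H^{-2}},\qquad|(\mathcal B(C_0)f,f)|\le C|C_0|\,\|f\|^2 .
$$

Pass to the limit in the equations for $f_i$ and for $\|f_i\|^2$. The renormalization theorem [5], applied to each spherical harmonic coefficient of $\bar f$, gives the equation for $\|\bar f\|^2$. Subtracting, we obtain

$$
\tfrac12(\partial_t+v\cdot\nabla)\Xi=\varepsilon^{-1}\overline{(\Delta_mf',f')}+\overline{\big(\mathcal B(\bar\kappa+2\alpha\varepsilon^{-1}P)f'+\mathcal B(\kappa')f,\ f'\big)},\qquad\Xi|_{t=0}=0 .
$$

The right side belongs to $L^2_{t,x}$. By (6.1), it is at most $C(1+|\nabla v|)\Xi$. Renormalizing again gives

$$
\int\ln(1+\Xi(t)/s)\,dx\le C\int_0^t\!\!\int(1+|\nabla v|)\qquad\text{for all }s>0 .
$$

Letting $s\to0$ shows that $\Xi=0$.

Thus all moments of $f_i$ converge strongly, and we can pass to the limit in both equations. The entropy bound gives $f_i\rightharpoonup\bar f$ in $L^1$. The entropy and the Fisher information are convex, and $P_i$ converges uniformly. So (1.6) follows by lower semicontinuity. This proves Theorem 1.2. ∎
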